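\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[T1]{fontenc}

\newcommand{\bw}{{\mathop{\rm bw}}}
\newcommand{\tw}{{\mathop{\rm tw}}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ov}{\overline}
\newcommand{\PP}{{\mathcal P}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent{\bf Proof:~}}{$\Box$\medskip}

\begin{document}

\begin{center}
{\Large Subquadratic Time Exact Algorithm

for Branchwidth of Planar Graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
We show that the branchwidth $k$ of a planar graph with $n$ vertices can be
computed exactly, by a deterministic algorithm, in $\tO(nk)$ time. As
$k=O(\sqrt n)$, the running time is always $\tO(n^{3/2})$. This is the first
subquadratic exact algorithm for the problem. The previous bound is $O(n^2)$ for
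testing one value of $k$, by the ratcatcher algorithm of Seymour and Thomas
(1994). We also construct a branch-decomposition of minimum width in $\tO(n^2)$
expected time, improving the $O(n^3)$ bound of Gu and Tamaki.

\noindent{\bf Key words:} Branchwidth, branch-decompositions, planar graphs,
ratcatcher, tangles, exact algorithm.

\section{Introduction}

A branch-decomposition takes a graph apart along a tree of small vertex cuts.
The branchwidth $\bw(G)$, due to Robertson and Seymour \cite{RS91}, measures how
small these cuts can be. It satisfies
$\bw(G)\le \tw(G)+1\le \frac32\bw(G)$ when $\bw(G)\ge2$, where $\tw(G)$ is the
treewidth. Dynamic programming over a decomposition typically costs time
exponential in its width, so the exact value of the width matters.

For general graphs, computing the branchwidth is NP-hard \cite{ST94}, and so is
approximating it within a constant factor \cite{Bon26}. A linear time algorithm
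exists for each fixed width \cite{BT97}, but its dependence on the width is
exponential.

Planar graphs are the best known class on which the problem is tractable. For a
planar graph $G$ with $n$ vertices, the ratcatcher algorithm of Seymour and Thomas
\cite{ST94} tests $\bw(G)\le k$ in $O(n^2)$ time. Repeated tests yield an optimal
decomposition in $O(n^4)$ time, which Gu and Tamaki \cite{GT08} reduce to
$O(n^3)$. These algorithms have been implemented and tuned \cite{BGZ16,Hic05} and
are used as subroutines for larger graph classes \cite{TW23}. The bounds $O(n^2)$
and $O(n^3)$ have nevertheless remained the best known; see \cite{KKT26} for a
recent account.

The faster algorithms all give up exactness. Tamaki \cite{Tam03} has a linear
time heuristic. For a given $k$, Gu and Tamaki \cite{GT11} obtain the factor
$c+1+\delta$ in $O(n^{1+1/c})$ time, and Kammer and Tholey \cite{KT} obtain a
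constant factor in $O(nk^2)$ time. Gu and Xu \cite{GX}, whose paper is our
starting point, obtain the factor $2+\delta$ in
$\min\{O(n\log^3n),O(nk^2)\}$ time.

We show that exactness does not require quadratic time. Throughout, $\tO$ hides
factors polynomial in $\log n$.

\begin{theorem}\label{theo-1}
Let $G$ be a planar graph with $n$ vertices and branchwidth $k\ge1$. The value
$k$ can be computed deterministically in $\tO(nk)$ time, and a
branch-decomposition of width $k$ can be constructed in $\tO(n^2)$ expected time.
\end{theorem}

Planar graphs have $k=O(\sqrt n)$ \cite{FT06}, so the first bound is at most
$\tO(n^{3/2})$. It is near-linear when $k$ is polylogarithmic. The theorem also
gives a $1.5$-approximation of $\tw(G)+1$ in $\tO(nk)$ time, and a corresponding
tree-decomposition in $\tO(n^2)$ expected time.

Our first algorithm solves the game of \cite{ST94} without listing its states. A
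ratcatcher walks on the radial graph of $G$. Its noise covers a ball of radius
$k$, and the rat hides in a \emph{hole} of this ball. There can be $\Theta(n^2)$
pairs of a position and a hole. We cut the graph recursively into pieces. Seen
from a piece with $b$ boundary edges, the outside positions have only $O(b^2)$
different distance functions up to additive constants. This kind of compression
originates with Li and Parter \cite{LP19}, and the quadratic bound is a recent
theorem of Fredslund-Hansen, Mozes and Weimann \cite{FMW26}; both papers apply it
to the diameter.

The difficulty in our setting is that the survival of the rat in a hole is a
global property, and is not visibly a function of local distances. We prove two
facts about tangles to overcome this. First, the hole chosen by a tangle depends
monotonically on the distances to the hole (Lemma~\ref{lem-mono}). So the closest
position with a given distance function can stand in for all the others. Second,
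in a piece of size $O(k^2)$ and small diameter, only $O(b)$ holes of each position
can be chosen (Lemma~\ref{lem-marker}). The game then becomes a propagation
process of size $\tO(nk)$.

\begin{theorem}\label{theo-2}
Given a planar graph $G$ with $n$ vertices and an integer $k\ge1$, one can decide
deterministically in $\tO(nk)$ time whether $\bw(G)\le k$.
\end{theorem}

The constructions in \cite{GT08,ST94} find one link of the decomposition at a
time. Our second algorithm uses divide and conquer instead. After the edge
lengths are perturbed, the optimal width identifies a cut of an optimal
decomposition. Such a cut may be very unbalanced. We show that this is corrected
if we first discount the regions of small size that can be decomposed on their
own, and afterwards split along shortest paths.

\begin{theorem}\label{theo-3}
Given a planar graph $G$ with $n$ vertices and $k=\bw(G)$, one can construct a
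branch-decomposition of $G$ of width $k$ in $\tO(n^2)$ expected time.
\end{theorem}

Theorem~\ref{theo-2}, with doubling and binary search on $k$, and
Theorem~\ref{theo-3} together give Theorem~\ref{theo-1}.
Section~\ref{sec-prel} sets up carvings, tangles and holes.
Sections~\ref{sec-dec} and~\ref{sec-con} contain the two algorithms, and
Section~\ref{sec-rem} lists what remains open.

\section{Preliminaries}\label{sec-prel}

A tree is \emph{ternary} if its nodes have degree one or three; its edges are
called \emph{links}. A \emph{branch-decomposition} of $G$ is a ternary tree whose
leaves are the edges of $G$. Each link divides $E(G)$ into two sets, and its order
is the number of vertices incident to both. The width is the largest order of a
link, and $\bw(G)$ is the least possible width. Forests are easy, and the
branchwidth of any other graph is the maximum over its biconnected components,
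whose decompositions are easily combined. So we assume that $G$ is a simple
biconnected plane graph, that $n\ge3$, and that $2\le k\le n$.

Let $H$ be a biconnected plane graph, possibly with parallel edges, with positive
rational edge lengths and distance function $d$. Let $F$ be its set of faces and
$M$ its dual, so $V(M)=F$. We identify each edge with its dual edge. For
$X\subseteq F$, let $\ov X=F\setminus X$, let $V(X)$ be the set of vertices of $H$
on faces of $X$, and let $\partial X$ be the set of edges with exactly one face in
$X$. The set of ends of these edges is $V(\partial X)$. The \emph{order}
$\omega(X)$ is the total length of $\partial X$. As for any cut function,
\begin{align}
\omega(X)+\omega(Y)&\ge\omega(X\cap Y)+\omega(X\cup Y),\label{eq-sub}\\
\omega(X)+\omega(Y)&\ge\omega(X\setminus Y)+\omega(Y\setminus X).\label{eq-pos}
\end{align}
We call $X$ \emph{connected} if $M[X]$ is connected. It is a \emph{disk} if $X$
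and $\ov X$ are nonempty and connected, or equivalently if $\partial X$ is a cycle
of $H$. The edges used an odd number of times by a closed walk of $H$ form
$\partial X$ for a unique pair $\{X,\ov X\}$, the \emph{sides} of the walk.

Let $\PP$ be a partition of $F$ into at least two sets. A \emph{carving over
$\PP$} is a ternary tree whose leaves, called \emph{parts}, are nonempty sets that
partition $F$, each contained in a member of $\PP$. Each link divides $F$ into two
\emph{sides}, and the \emph{width} is the largest order of a side. The carving is
\emph{full} if all parts are singletons, and is a \emph{bond carving} if all sides
are disks.

The \emph{radial graph} of $G$ has a black vertex for each vertex of $G$, a white
vertex for each face of $G$, and an edge of length one for each incidence. Its
faces are quadrilaterals, and they correspond to the edges of $G$.

\begin{lemma}{\rm\cite{ST94}}\label{lem-st}
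(a) $\bw(G)\le k$ if and only if the radial graph has a full carving of width at
most $2k$. Such a carving is a branch-decomposition of $G$ of width at most $k$.

(b) If all parts of a carving of $H$ are disks, then there is a bond carving with
the same parts and no larger width.
\end{lemma}

Part (a) is (7.2) of \cite{ST94}. Part (b) is (5.1) of \cite{ST94}, applied to $M$
with each part contracted; this graph has no cut vertex.

Fix a threshold $t\ge0$. A set of faces is \emph{short} if its order is at most
$t$, and a closed walk is short if its length is at most $t$. A \emph{$t$-tangle}
declares, for each short $X$, one of $X,\ov X$ to be \emph{small} and the other
\emph{big}, so that no three small sets cover $F$. We often use the following
consequence.
\begin{equation}\label{eq-two}
\mbox{A short subset of the union of two small sets is small.}
\end{equation}
The tangle is \emph{over $\PP$} if all short subsets of members of $\PP$ are small.

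\begin{lemma}{\rm\cite{RS91}}\label{lem-dual}
If there is no carving over $\PP$ of width at most $t$, then there is a $t$-tangle
over $\PP$.
\end{lemma}

This is (3.5) of \cite{RS91}; see also \cite{Gro16}. That statement assumes that
the short subsets of members cover $F$. If they miss a face, then the short sets
avoiding this face are the small sets of the required tangle.

We next describe the ratcatcher game in the form that we need. A \emph{position}
is a vertex or an edge of $H$. For a position $p$ and an edge $f$, let $\ell_p(f)$
be the least length of a closed walk containing both. The edge $f$ is \emph{noisy}
for $p$ if $\ell_p(f)\le t$, and \emph{quiet} otherwise. The \emph{holes} of $p$
are the vertex sets of the components of $M$ after the noisy edges are deleted. If
$x$ is an end of an edge $e$, then each hole of $x$ is contained in a hole of $e$.

Let $T$ be a shortest path tree of $H$ rooted at $x$. The edges outside $T$ form a
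spanning tree $T^*$ of $M$. For $f=uv$ in $T^*$, let $W_f$ be the closed walk
formed by $f$ and the tree paths from $x$ to $u$ and $v$. Its length is
$\ell_x(f)$. Modulo two it is the fundamental cycle $C_f$, whose sides are the
components of $T^*-f$.

\begin{lemma}\label{lem-true}
Fix a $t$-tangle, a vertex $x$ and a tree $T$ as above.
\begin{itemize}
\item[(a)] The holes of $x$ are the components of $T^*$ minus its noisy edges.
\item[(b)] Exactly one hole $h(x)$ of $x$ lies in the big side of every short
closed walk through $x$.
\item[(c)] For each edge $e=xx'$, the holes $h(x)$ and $h(x')$ lie in the same
hole of $e$.
\end{itemize}
\end{lemma}
\begin{proof}
If $f\in T^*$ is noisy, then so is every edge of $W_f$. Hence no quiet edge joins
the two components of $T^*-f$. This gives (a), and also the uniqueness in (b).

Direct each noisy edge $f$ of $T^*$ toward the big side of $C_f$, and let $h$ be a
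hole with no outgoing edge. The components of $T^*-h$ are small. So, for each noisy
$f\in T^*$, the side of $C_f$ avoiding $h$ is small. Let $v_0,\dots,v_r$ be a short
closed walk with $v_0=v_r=x$. Replace its portion up to $v_i$ by the tree path to
$v_i$. The new walk is short, so it has a side $X_i$ avoiding $h$. We have
$X_r=\emptyset$. The symmetric difference of $X_i$ and $X_{i+1}$ is empty or is the
small side of $C_f$ for the noisy edge $f=v_iv_{i+1}$. By (\ref{eq-two}) and
induction, $X_0$ is small. This proves (b).

For (c), let $f=uv\in T^*$ be noisy for $e$. Take a short closed walk that starts
at $x$, traverses $f$ from $u$ to $v$, and ends with $e$. If $f\ne e$, replace its
initial portion by the tree path to $u$, or by the tree path to $v$. This gives two
short closed walks through $x$ and $x'$ whose sum modulo two is $C_f$. If $f=e$,
then $W_f$ itself is such a walk. By (b), these walks do not separate $h(x)$ from
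$h(x')$, so neither does $C_f$. The boundary of any hole of $e$ is a sum of such
cycles $C_f$, and (c) follows.
\end{proof}

We call $h(x)$ the \emph{true hole} of $x$, and the components of $T^*-h(x)$ its
\emph{sectors}. Each sector is a small disk, bounded by $C_f$ for some
$f\in\partial h(x)$. A face that is incident to $x$ and forms a small singleton is
not in $h(x)$, by (b).

An \emph{escape} is a family of sets $A(x)\subseteq F$, $x\in V(H)$, such that for
every edge $e=xx'$ and every hole $Q$ of $e$,
\[
A(x)\cap Q\ne\emptyset\quad\Longleftrightarrow\quad A(x')\cap Q\ne\emptyset .
\]
This is a variant of the antipodality of \cite{ST94}. The true holes of a tangle
form an escape. An escape \emph{visits} a disk $X$ if $A(x)\cap X\neq\emptyset$ for
some $x\in V(\partial X)$.

\begin{lemma}\label{lem-catch}
Consider an escape and a bond carving of width at most $t$. Every visited side
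contains a visited part. If some $A(x)$ is nonempty, then some part is visited.
\end{lemma}
\begin{proof}
Let $X$ be a visited side. For $e\in\partial X$, all of $\partial X$ is noisy for
$e$, so each hole of $e$ lies in $X$ or in $\ov X$. Walking around $\partial X$, we
see that $A(x)$ meets $X$ for every $x\in V(\partial X)$. If $X$ is not a part,
then it is the disjoint union of two sides $X_1,X_2$. The cycles $\partial X_1$ and
$\partial X_2$ are distinct and share an edge, and a vertex where they diverge lies
on $\partial X$. Hence $X_1$ or $X_2$ is visited, and we continue downward.
Finally, if some $A(x)$ is nonempty then all are, so each link has a visited side.
\end{proof}

\section{$\tO(nk)$ time algorithm}\label{sec-dec}

In this section $H$ is the radial graph, $t=2k$, and a \emph{tangle} is a
$2k$-tangle over the partition into singletons. The graph $M$ is planar and
$4$-regular, and $|F|=O(n)$.

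For a vertex $x$ put $d_x(v)=d(x,v)$. For an edge $e=xx'$ put
\[
d_e(v)=\max\{d_x(v),d_{x'}(v)\}=1+\min\{d_x(v),d_{x'}(v)\}.
\]
For a position $p$, give each edge $f=uv$ the \emph{weight}
$w_p(f)=d_p(u)+d_p(v)$. Then $\ell_p(f)$ is $w_p(f)$ rounded up to an even number.
This is clear for a vertex. For an edge $e$ it follows from bipartiteness: $u$ and
$v$ are nearest to different ends of $e$ if $d_e(u)=d_e(v)$, and to the same end
otherwise. Therefore
\[
\mbox{$f$ is quiet for $p$ if and only if $w_p(f)>2k$.}
\]

\subsection{Monotonicity of true holes}

Fix a tangle. For an integer $\rho$ with $0\le\rho\le k$, it induces a
$2\rho$-tangle. At threshold $2\rho$, an edge is noisy for a vertex $x$ exactly
when both its ends are within distance $\rho$ of $x$. Let $h(x,\rho)$ be the true
hole at this threshold, so $h(x)=h(x,k)$. The next lemma compares the true holes of
two vertices that may be far apart.

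\begin{lemma}\label{lem-mono}
Let $x,y$ be vertices, let $0\le\rho,\sigma\le k$, and let $h=h(x,\rho)$. If
$d_x(v)-\rho\le d_y(v)-\sigma$ for all $v\in V(h)$, then $h\subseteq h(y,\sigma)$.
\end{lemma}
\begin{proof}
Let $U=\{v\mid d_x(v)-\rho\le d_y(v)-\sigma\}$ and $U'=V(H)\setminus U$. By the
triangle inequality, every shortest path from $x$ to a vertex of $U$ lies in $U$,
and every shortest path from $y$ to a vertex of $U'$ lies in $U'$. So $U'$ is
empty, or it induces a connected subgraph containing $y$.

Fix a shortest path tree $T$ rooted at $x$. Since $V(h)\subseteq U$, the boundary
of each sector of $h$ has all its vertices in $U$. Hence all faces incident to
vertices of $U'$ lie in a single sector $S$. Put $S=\emptyset$ if $U'=\emptyset$.

The quiet edges that connect $h$ are also quiet for $y$ at threshold $2\sigma$, so
$h$ lies in one hole of $y$. Suppose that this hole is not $h(y,\sigma)$. By
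Lemma~\ref{lem-true}(a), there is a closed walk $L$ of length at most $2\sigma$,
formed by an edge $uv$ and shortest paths from $y$ to $u$ and $v$, whose big side
$X$ avoids $h$. We show that $X$ is small, which is a contradiction.

We use the following observation. If $Y\subseteq F$ avoids $h$ and every edge of
$\partial Y$ is incident to a face of $S$, then $Y\subseteq S$. Indeed, $\ov S$ is
connected, contains $h$, and is not cut by $\partial Y$.

If $L$ has no vertex in $U$, the observation gives $X\subseteq S$, so $X$ is small.
Otherwise, the vertices of $U$ form a final segment, possibly empty, of each of the
two shortest paths. So they form one subwalk $L'$ of $L$, say from $z_1$ to $z_2$.
Close $L'$ by the paths of $T$ from $x$ to $z_1$ and $z_2$, and call the result
$W$. If $z\in U$ lies on the path from $y$ to $u$, then
\[
d_x(z)+d(z,u)\le d_y(u)+\rho-\sigma ,
\]
and likewise for $v$. If $u,v\in U$, it follows that $W$ has length at most
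$d_y(u)+d_y(v)+1+2(\rho-\sigma)\le2\rho$. If only one of them, say $u$, is in $U$,
then $W$ has length at most $2(d_y(u)+\rho-\sigma)\le2\rho$. In both cases $W$ has
a small side $X_1$ avoiding $h$.

If $U'=\emptyset$, then $z_1=z_2=y$ and $X=X_1$. Otherwise let $Y$ be the symmetric
difference of $X$ and $X_1$. Each edge of $\partial Y$ has an end in $U'$ or lies
on the path of $T$ between $z_1$ and $z_2$. Both $z_i$ have a neighbor in $U'$, so
both are in $V(S)$. The tree path between them uses only edges incident to faces of
$S$, because all but one edge of the cycle $\partial S$ is in $T$. The observation
gives $Y\subseteq S$. Thus $X\subseteq X_1\cup S$, and $X$ is small by
(\ref{eq-two}).
\end{proof}

\subsection{Pieces and classes}

By the planar separator theorem \cite{LT79}, any $Y\subseteq F$ with $|Y|\ge2$ can
be divided in linear time into two sets of size at most $\frac23|Y|$, joined by
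$O(\sqrt{|Y|})$ edges of $M$. If we repeat this down to singletons, all sets that
occur have order at most $\omega(Y)+O(\sqrt{|Y|})$. So (\ref{eq-two}) gives an
absolute constant $\epsilon>0$ such that
\begin{equation}\label{eq-area}
\mbox{if $|Y|\le\epsilon k^2$ and $\omega(Y)\le k$, then $Y$ is small in every
tangle.}
\end{equation}
In particular there is no tangle if $|F|\le\epsilon k^2$. We assume
$|F|>\epsilon k^2$ from now on.

A \emph{hierarchy} is a rooted tree of depth $O(\log n)$ whose nodes, called
\emph{pieces}, are connected subsets of $F$. The root is $F$, the leaves are
singletons, and the children of a piece partition it. A \emph{cut edge} of a piece
$R$ is an edge of $M$ between two different children of $R$. Let $s_R$ be the
number of cut edges of $R$, and let $b_R=\omega(R)$. Some pieces, which together
partition $F$, are designated as \emph{base} pieces. Their proper ancestors are the
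\emph{high} pieces.

\begin{lemma}\label{lem-hier}
In $\tO(nk)$ time we can either conclude that $\bw(G)>k$ or find a hierarchy, with
a high root, that has the following properties.
\begin{itemize}
\item[(a)] If a base piece $B$ is not a singleton, then $k\ge100$,
$|B|\le\epsilon k^2$, and any two vertices of $V(B)$ are at distance at most
$k/25+2$.
\item[(b)] $s_R=\tO(\min\{k,\sqrt{|R|}\})$ for all $R$, and $s_R=\tO(|R|/k)$ for
high $R$.
\item[(c)] $b_R=\tO(k)$ for all $R$, and $\sum_R(b_R^3+s_R^3)=\tO(nk)$.
\end{itemize}
\end{lemma}
\begin{proof}
If $\bw(G)\le k$ then $\bw(M)\le2k+1$: take a full carving of width at most $2k$
and hang each edge of $M$ below the leaf of one of its ends. Run the
$O(n\log^3n)$ time algorithm of \cite{GX} with parameter $2k+1$ on the simple graph
underlying $M$. It either shows that $\bw(M)>2k+1$, and we stop, or it returns a
branch-decomposition of width $O(k)$. List the leaves of this decomposition depth
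first, with the larger subtree first. Each prefix of the list is a union of
$O(\log n)$ subtrees, so it shares $O(k\log n)$ vertices of $M$ with the rest.
Order $F$ by first appearance in the list. As $M$ has degree four, every initial
segment of $F$ has $O(k\log n)$ boundary edges.

We now divide pieces in three phases. After each division, the connected
components of the resulting sets become the children.

While $|R|>\max\{1,\epsilon k^2\}$, divide $R$ at its median in the above ordering.
This cuts $O(k\log n)$ edges.

Next, divide each remaining piece $R$ once into clusters of radius at most $k/100$
in $M$, cutting $O(|R|\log n/k)$ edges. This is done by ball growing \cite{Awe85}:
grow a ball in the remaining graph until it has $O(\log n/k)$ outgoing edges per
vertex, remove it, and repeat. For $k<100$ the clusters are singletons. The
clusters are the base pieces; if there is only one, $R$ itself is a base piece.
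Each face has diameter two in $H$, so (a) holds.

Finally, divide the base pieces down to singletons by planar separators. The size
bounds of the three phases give (b).

For (c), let $b_{R,A}$ count the edges of $\partial R$ that are cut edges of $A$.
Then $b_R=\sum_Ab_{R,A}$, summed over the $O(\log n)$ proper ancestors of $R$. So
$b_R=\tO(k)$. For fixed $A$ we have $\sum_Rb_{R,A}=O(s_A\log n)$. Hence
$\sum_Rb_R^3=\tO(\sum_As_A^3)$, and $\sum_As_A^3=\tO(k\sum_A|A|)=\tO(nk)$.
\end{proof}

A position is \emph{inner} for a piece $R$ if all faces incident to it are in $R$,
and \emph{outer} otherwise. If $p$ is outer and $v\in V(R)$, then
$d_p(v)=\min\{d_p(a)+d(a,v)\mid a\in V(\partial R)\}$. Two outer vertices $p,q$ are
\emph{equivalent for $R$} if $d_p-d_q$ is constant on $V(\partial R)$, and hence on
$V(R)$. Two outer edges are equivalent if this difference is an even constant. Each
inner position forms a class by itself.

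We write $[p]_R$ for the class of $p$. Its \emph{representative} $p_R$ is a fixed
member whose distances to $V(R)$ are smallest. The \emph{offset} $o_R(p)\ge0$ is
the value of $d_p-d_{p_R}$ on $V(R)$. We note three properties.
\begin{itemize}
\item[(C1)] Positions equivalent for $R$ are equivalent for every piece contained
in $R$.
\item[(C2)] If edges $e$ and $g$ are equivalent, with ends $x\in e$ and $y\in g$ of
the same color, then $x$ and $y$ are equivalent and $d_x-d_y=d_e-d_g$ on $V(R)$.
Indeed, $d_x(v)$ is $d_e(v)$ or $d_e(v)-1$, and the colors of $x$ and $v$ determine
its parity.
\item[(C3)] On the edges incident to faces of $R$ we have $w_p=w_{p_R}+2o_R(p)$. So
such an edge is quiet for $p$ if it is quiet for $p_R$.
\end{itemize}

The next lemma adapts the bound of \cite{FMW26} to edges. We include a proof, in
the style of the counting argument for weakly separated sets in \cite{LZ98}.

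\begin{lemma}\label{lem-count}
A piece $R$ has $O(|R|)$ inner classes and $O(b_R^2)$ outer classes.
\end{lemma}
\begin{proof}
The first bound is clear. Every outer vertex is an end of an outer edge, so by (C2)
it suffices to count the classes of outer edges. Each component $D$ of $M-R$ is a
disk, because $R$ is connected. Let $a_0,\dots,a_{b-1}$ be its boundary cycle. The
lengths $b$ of these cycles sum to $b_R$.

Let $H_D$ be the subgraph formed by the edges on faces of $D$. For an edge $e$ of
$H_D$, define $\delta_e$ like $d_e$, but with distances taken in $H_D$. Then
$d_e(v)=\min_i(\delta_e(a_i)+d(a_i,v))$ for $v\in V(R)$. So it is enough to show
that there are $O(b^2)$ different sequences
$\phi_e(i)=\delta_e(a_i)-\delta_e(a_0)$, $0\le i<b$.

For edges $e,g$ and any $\theta$, the set
$\{v\mid\delta_e(v)-\delta_g(v)\le\theta\}$ contains a shortest path from each of
its vertices to the nearest end of $e$. So it is empty or connected in $H_D$.
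Symmetrically, so is its complement. By planarity, these two sets do not alternate
on four vertices of the boundary cycle.

Suppose that $\phi_e(j)=\phi_g(j)$ and that $\phi_e(i)>\phi_g(i)$ for some $i<j$,
where $j\le b-2$. Then $\phi_e(j+1)\le\phi_g(j+1)$, for otherwise
$a_0,a_i,a_j,a_{j+1}$ would alternate. Now consider the distinct prefixes
$(\phi_e(0),\dots,\phi_e(j))$ with a given last value. For any two of them, all
next values of one are at most all next values of the other. Only three next values
are possible. So these prefixes have at most two more extensions in total than
there are prefixes. There are at most $2j+1$ last values. The number of sequences
is therefore at most $1+\sum_{j=0}^{b-2}2(2j+1)\le2b^2$.
\end{proof}

\begin{lemma}\label{lem-class}
In $\tO(nk)$ time we can list the classes of all pieces $R$, with the following
data for each representative $p$: the values of $d_p$ on $V(\partial R)$; its class
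and offset for each child of $R$; and, if $p$ is an edge, the classes and offsets
of its ends for $R$.
\end{lemma}
\begin{proof}
We proceed downward from the root, for which all positions are inner. Suppose that
the classes of $R$ are known, with the data on the ends of the representative
edges. Form a digraph whose nodes are the vertex classes. For each representative
edge $xx'$, taken in both directions, add an arc from $[x]_R$ to $[x']_R$ of length
$1+o_R(x')-o_R(x)$, provided that this length is positive. By (C2), equivalent
edges would give the same arcs.

For $v\in V(R)$ and a representative vertex $x$, we claim that $d_x(v)$ is the
distance from $[x]_R$ to $[v]_R$ in this digraph. Note that $v$ represents its own
class. Along any arc, the distance from the representative to $v$ drops by at most
the length of the arc. Conversely, if $x\ne v$ and $x'$ follows $x$ on a shortest
path to $v$, then the arc to $[x']_R$ has length $1+o_R(x')>0$, and the distance
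drops by exactly this amount. The claim follows by induction on $d_x(v)$.

Run Dijkstra's algorithm toward each of the $O(b_R+s_R)$ boundary vertices of the
children of $R$. This gives $d_p$ on these vertices for every representative $p$.
For each child, we set aside its inner positions and sort the remaining vectors,
normalized by subtracting a constant (an even one for edges). By (C1) this yields
its classes, representatives and offsets, and the data on ends follow from those
for $R$. The time spent on $R$ is $\tO((|R|+b_R^2)(b_R+s_R))$. These bounds sum to
$\tO(nk)$ by Lemma~\ref{lem-hier}.
\end{proof}

By descending from the root, we can now find $[p]_R$ and $o_R(p)$ for any $p$ and
$R$ in $\tO(1)$ time.

\subsection{Markers}

For a piece $R$, let $M_R$ be $M[R]$ together with one pendant edge, ending in a
new \emph{pendant vertex}, for each edge of $\partial R$. Let $T(R,p)$ be the
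maximum spanning tree of $M_R$ under $w_p$, with ties broken by a fixed ordering of
the edges. It depends only on $[p]_R$. For a vertex $x$, the \emph{markers} of $x$
in $R$ are the nodes of degree at least three in the smallest subtree of $T(R,x)$
that contains all pendant vertices. They are faces of $R$, and there are at most
$b_R$ of them.

\begin{lemma}\label{lem-marker}
Fix a tangle. If $h(x)$ is contained in a base piece $B$, then it contains a marker
of $x$ in $B$.
\end{lemma}
\begin{proof}
If $B$ is a singleton, its face is a marker. Assume it is not. The minimum spanning
tree $T$ of $H$ under $w_x$ is a breadth first search tree from $x$, as one sees by
running Kruskal's algorithm. Its complement $T^*$ is the maximum spanning tree of
$M$. Every edge of $T^*$ inside $B$ therefore belongs to $T(B,x)$.

Suppose that three sectors of $h(x)$ contain faces outside $B$. In each of them,
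follow $T^*$ from $h(x)$ up to the first edge of $\partial B$. This gives three
pendant vertices whose connecting subtree in $T(B,x)$ branches at a face of $h(x)$.
That face is a marker.

Otherwise, at most two sectors cover $\ov B$. Let $Y\subseteq B$ be the complement
of their union. Then $\partial Y$ is contained in two edges and four shortest paths
from $x$, and each of its edges has both ends in $V(B)$. By
Lemma~\ref{lem-hier}(a), a shortest path has at most $k/25+2$ such edges. So
$\omega(Y)\le4(k/25+2)+2\le k$, and $Y$ is small by (\ref{eq-area}). Now three
small sets cover $F$, a contradiction.
\end{proof}

We store the trees in reduced form, as in sparsification \cite{EGIS96}. The
\emph{terminals} of $T(R,p)$ are its pendant vertices and, if $p$ is an edge, the
markers of both ends of $p$ in $R$. Take the smallest subtree containing the
terminals. Replace each maximal path whose internal nodes are non-terminals of
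degree two by its lightest edge. The resulting tree $\tau(R,p)$ has size $O(b_R)$.
For every $\theta$, two of its nodes are connected by edges of weight greater than
$\theta$ in $\tau(R,p)$ if and only if they are so connected in $M_R$.

\begin{lemma}\label{lem-tree}
The markers and the trees $\tau(B,p)$, for all base pieces $B$ and all their
representatives $p$, can be computed in $\tO(nk)$ time.
\end{lemma}
\begin{proof}
We go upward from the singletons, treating vertices before edges. For a piece $R$
and a representative $p$, take the trees $\tau(R',p)$ of the children $R'$, with
weights adjusted by (C3). Identify the two pendant vertices of each cut edge of
$R$; this amounts to subdividing that edge into two halves of its weight. Compute a
maximum spanning tree of the union and reduce it.

The result is $\tau(R,p)$, for three reasons. An edge outside $T(R',p)$ is lightest
on a cycle, so it is outside $T(R,p)$. A path that was replaced by one edge either
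survives entirely or loses just its lightest edge. Finally, a marker of a vertex in
$R$ is also its marker in a child, because its three branches leave that child by
different edges; so all terminals are present. The time is $\tO(b_R+s_R)$ per
class, and it sums as in Lemma~\ref{lem-class}.
\end{proof}

\subsection{Algorithm for Theorem~\ref{theo-2}}

We say that a quiet edge lies in the hole that contains its two faces. Let $R$ be a
base or high piece, and let $\pi$ be a vertex class for $R$ with representative
$y$. A \emph{token} is a triple $(R,\pi,z)$ such that
\begin{itemize}
\item if $R$ is a base piece, $z$ is a marker of $y$ in $R$;
\item if $R$ is high, $z$ is a cut edge of $R$ that is quiet for $y$; and
\item if $\pi$ is an outer class, the hole of $y$ containing $z$ is a subset of $R$.
\end{itemize}
The token is \emph{located} at $z$, and it is a token \emph{of} every vertex
$x\in\pi$. By (C3), it lies in a hole of each such $x$, and in a hole of each edge
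at $x$. A single token may thus be shared by many vertices. All tokens start alive,
and they are killed by two rules.
\begin{itemize}
\item[(K1)] Kill each token of $x$ that is located at a face incident to $x$.
\item[(K2)] Let $Q$ be a hole of an edge with ends $x$ and $x'$, in either order.
If $x$ has no live token in $Q$, kill all tokens of $x'$ in $Q$.
\end{itemize}

\noindent{\bf Procedure} Width-Test$(G,k)$\\
{\bf Input:} A simple biconnected plane graph $G$ and an integer $k\ge2$.\\
{\bf Output:} Yes if $\bw(G)\le k$, and No otherwise.
\begin{enumerate}
\item If $|F|\le\epsilon k^2$, return Yes. Otherwise apply Lemma~\ref{lem-hier},
and return No if it concludes that $\bw(G)>k$.
\item Compute the classes, markers and reduced trees by Lemmas~\ref{lem-class}
and~\ref{lem-tree}.
\item Create the tokens, and apply (K1) and (K2) until nothing changes.
\item Return Yes if all tokens are dead, and No otherwise.
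\end{enumerate}

\begin{lemma}\label{lem-correct}
Some token survives Step 3 if and only if $\bw(G)>k$.
\end{lemma}
\begin{proof}
Suppose that a token survives. Let $A(x)$ consist of the locations of the surviving
tokens of $x$, with each edge replaced by its two faces. By (K2) this is an escape.
No face of $A(x)$ is incident to $x$, by (K1) and because all edges of such a face
are noisy for $x$. So no singleton is visited. By Lemmas~\ref{lem-catch}
and~\ref{lem-st}, $\bw(G)>k$.

Conversely, suppose that $\bw(G)>k$, and fix a tangle by Lemma~\ref{lem-dual}. Call
a token $(R,\pi,z)$ \emph{true} if $z$ lies in the true hole of the representative
of $\pi$. We prove two claims.

\emph{Every true token of $x$ lies in $h(x)$.} This is immediate if $x$ is inner
for its piece $R$. Otherwise $h(x_R)\subseteq R$, and $d_{x_R}\le d_x$ on $V(R)$.
Lemma~\ref{lem-mono} gives $h(x_R)\subseteq h(x)$.

\emph{Every vertex $x$ has a true token.} Choose a minimal base or high piece $R$
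with $h(x_R)\subseteq R$; the root is a candidate. If $R$ is a base piece,
Lemma~\ref{lem-marker} supplies the token. Let $R$ be high, and suppose that
$h(x_R)$ lies in a child $R'$. Put $y=x_{R'}$ and $c=o_{R'}(x_R)$. By (C1),
$d_{x_R}=d_y+c$ on $V(R')$. The boundary edges of $h(x_R)$ are noisy for $x_R$. So
$c\le k$, and these edges are noisy for $y$ at threshold $2(k-c)$.
Lemma~\ref{lem-mono} gives $h(x_R)\subseteq h(y,k-c)$, and therefore these two sets
are equal. A second application of the lemma gives
\[
h(y)\subseteq h(y,k-c)=h(x_R)\subseteq R',
\]
contrary to the choice of $R$. Thus $h(x_R)$ meets two children of $R$. It contains
a quiet cut edge of $R$, which gives a true token of $x$.

Now consider the first true token to be killed. By the first claim, it is not
killed by (K1). Suppose that (K2) kills it as a token of $x'$ in a hole $Q$ of
$xx'$. Then $h(x')\subseteq Q$, so $h(x)\subseteq Q$ by Lemma~\ref{lem-true}(c). By
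the two claims, $x$ has a true token in $Q$, and this token is still alive. So the
rule does not apply. Hence all true tokens survive.
\end{proof}

Rule (K2) may have $\Theta(n^2)$ instances. We show that $\tO(nk)$ of them imply
the rest, and that their sets of tokens have a compact description.

\begin{lemma}\label{lem-prop}
Step 3 can be carried out in $\tO(nk)$ time.
\end{lemma}
\begin{proof}
Call a pair $(R,p)$, with $p$ a representative for $R$, \emph{stored} if $R$ is a
base piece, or if $R$ is high and $p$ is outer for $R$. Its \emph{skeleton} is the
union of the trees $\tau(B,p)$ over the base pieces $B\subseteq R$, in which the
two pendant vertices of each edge between base pieces are identified. For every
weight threshold, the skeleton has the same connectivity between its nodes as
$M_R$ with these edges subdivided. By Lemma~\ref{lem-hier}(b), its size is
\[
O\Big(\sum_{B\subseteq R}b_B\Big)=\tO(b_R+|R|/k).
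\]
A base piece $B$ contributes total size $O((|B|+b_B^2)b_B)$. A high piece $R$
contributes $\tO(b_R^2(b_R+|R|/k))=\tO(b_R^3+k|R|)$. So all skeletons can be built
in $\tO(nk)$ time. A node lies in a hole contained in $R$ exactly when quiet edges
do not connect it to a pendant vertex of $M_R$. We can therefore list all tokens,
of which there are $\tO(nk)$, and apply the $O(n)$ instances of (K1).

We describe sets of tokens by an acyclic network of \emph{gates}, each standing for
the union of its inputs. Let $(R,e)$ be stored, with $e=xx'$. Its skeleton has a
node at the location of each token of $x$ or $x'$ whose piece is contained in $R$.
Insert the edges of the skeleton by decreasing weight, and record the merging of
components in a binary \emph{merge tree}. At each node of the merge tree create two
gates, for these tokens of $x$ and of $x'$ in the corresponding component. By (C1)
and (C2), the same gates serve every edge in $[e]_R$. The offset changes only the
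weight at which the merge tree is cut, and the component of a given node at a given
weight is found in $O(\log n)$ time by an ancestor search.

Observe that a token lying in a hole $Q\subseteq R$ has its piece contained in $R$.
We install the following instances of (K2).

\emph{Type 1.} For each stored pair $(R,e)$, install the instances for all holes of
$e$ that are contained in $R$ and contain a token of an end of $e$. Their sets of
tokens are already gates.

\emph{Type 2.} Let $e=xx'$ be any edge. Its \emph{blocks} are the maximal pieces
that are base pieces or for which $e$ is outer. They partition $F$, and $(R,e_R)$
is stored for every block $R$. The edge $e$ is inner for every proper ancestor of a
block, so these ancestors form a chain. The edges between blocks are the cut edges
of the pieces of this chain, and there are $\tO(k)$ of them. For each of these
edges that is quiet for $e$, find its components in the merge trees of its two
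blocks, and join them. This produces all holes of $e$ that are not contained in a
block. The tokens of $x$ in such a hole are those in the gates of the joined
components, together with those located at the joining edges. We create one gate
for them and one for $x'$, and install the instances for this hole. This takes
$\tO(k)$ time for $e$.

Any other instance concerns a hole $Q$ of $e$ inside a block $R$. By (C3), $Q$ is a
union of holes of $e_R$. By (C1), (C2) and the observation above, the ends of $e$
and the corresponding ends of $e_R$ have the same tokens in $Q$. So this instance
follows from those of Type 1.

It remains to propagate, as for Horn formulas \cite{DG84}. Each gate counts its
inputs that still contain a live token. When the count reaches zero, it informs the
gates and instances that use it. An order to kill a gate is passed on to its
inputs, and only the first such order is passed on. The time is linear in the size
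of the network, which is $\tO(nk)$.
\end{proof}

We can now complete the proof of the decision theorem.

\medskip
\noindent{\bf Theorem~\ref{theo-2}.} {\it Given a planar graph $G$ with $n$
vertices and an integer $k\ge1$, one can decide deterministically in $\tO(nk)$ time
whether $\bw(G)\le k$.}
\medskip

\begin{proof}
Make the reductions of Section~\ref{sec-prel} and run Width-Test. Step 1 is correct
by (\ref{eq-area}) and Lemmas~\ref{lem-st}, \ref{lem-dual} and~\ref{lem-hier}.
Step 4 is correct by Lemma~\ref{lem-correct}. The running time follows from
Lemmas~\ref{lem-hier}, \ref{lem-class}, \ref{lem-tree} and~\ref{lem-prop}.
\end{proof}

\section{$\tO(n^2)$ time algorithm}\label{sec-con}

Let $k=\bw(G)$. An \emph{instance} is a biconnected plane graph $H$ with $m\ge3$
faces and positive integer edge lengths that has a full carving of width at most
$2k$. The task is to find such a carving, and the first instance is the radial
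graph. We suppress vertices of degree two, adding the lengths, so $H$ has $O(m)$
edges.

In each instance we add $5^{-i-1}$ to the length of the $i$th edge, and we put
$K=2k+\frac12$. A set has order at most $K$ exactly when its order was at most $2k$
before. If two walks use no edge more than four times and have equal lengths, then
they use each edge equally often. In particular, shortest paths are unique, and
$\omega(X)=\omega(Y)$ only if $Y\in\{X,\ov X\}$. We count a comparison of lengths
as $\tO(1)$ time, and justify this at the end. We compute all distances in
$\tO(m^2)$ time; they determine all values $\ell_p(f)$.

\subsection{Shortcuts and isometric disks}

This subsection collects standard tools. A nonempty set $X$ is \emph{carvable} if
it can be divided in two recursively, down to singletons, so that all sets that
occur, including $X$, have order at most $K$. We say that $X$ is \emph{tight in}
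$Y$ if $X\subseteq Y$ and $\omega(X)\le\omega(W)$ whenever
$X\subseteq W\subseteq Y$.

For a disk $Y$, let $H_Y$ be the plane graph formed by the edges on faces of $Y$.
Its faces are those of $Y$ and one more, denoted $\infty$. So $Y$ is carvable
exactly when $H_Y$ has a full carving of width at most $K$. A \emph{chord} of $Y$
is a path of $H_Y$ that joins two distinct vertices of the cycle $\partial Y$ and
is otherwise disjoint from this cycle. A \emph{shortcut} is a chord that is shorter
than both arcs of the cycle between its ends. It divides $Y$ into two disks of
smaller order. A disk is \emph{solid} if it has no shortcut.

\begin{lemma}\label{lem-tight}
(a) If $X$ is tight in $Y$, then $\omega(X\cap W)\le\omega(W)$ for all
$W\subseteq Y$. Consequently tightness is transitive, and a nonempty set that is
tight in a carvable set is carvable.

(b) A disk $Y$ that is not solid has a chord which is a shortest path of $H_Y$.
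Every such chord is a shortcut, and both resulting disks are tight in $Y$.
\end{lemma}
\begin{proof}
The inequality in (a) follows from (\ref{eq-sub}) and
$\omega(X\cup W)\ge\omega(X)$. If $Y$ is also tight in $Z$ and
$X\subseteq W\subseteq Z$, then $\omega(W)\ge\omega(W\cap Y)\ge\omega(X)$. For
carvability, intersect with $X$ all sets in the recursive division of $Y$.

For (b), the shortest path of $H_Y$ between the ends of a shortcut leaves
$\partial Y$, so it contains a chord. Any chord $L$ that is a shortest path is a
shortcut, by uniqueness. Let $X$ be one of its two disks, and let
$X\subseteq W\subseteq Y$. Then $\partial W$ contains the arc
$\partial X\cap\partial Y$. The rest of $\partial W$ has odd degree exactly at the
ends of $L$, so it contains a path of $H_Y$ between them. Thus
$\omega(W)\ge\omega(X)$.
\end{proof}

A disk $D$ is \emph{isometric} if $D$ and $\ov D$ are both solid. Equivalently,
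$\partial D$ contains the shortest path between any two of its vertices. We call
$D$ \emph{light} if $|D|\le m/3$. The following facts are familiar from work on
minimum cycle bases \cite{AIJMR09,BSW15,HM94}.

\begin{lemma}\label{lem-iso}
Any two light isometric disks are nested or disjoint. All of them can be listed in
$\tO(m^2)$ time.
\end{lemma}
\begin{proof}
Let $D,D'$ be two such disks. Suppose that $\partial D'$ contains edges of both
$M[D]$ and $M[\ov D]$. Then it contains a chord $L$ of $D$. The shortest path
between the ends of $L$ lies on both cycles, so it is the rest of $\partial D'$.
But then $\partial D'$ has no edge of $M[\ov D]$, a contradiction. Hence $D$ or
$\ov D$ lies in one side of $\partial D'$. The case $\ov D\subseteq D'$ is excluded
by the sizes, and the first claim follows.

A cycle bounds an isometric disk exactly when, for each of its vertices $x$, it is
a walk $W_f$ of the shortest path tree rooted at $x$. List the $O(m^2)$ pairs
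$(x,f)$ for which $W_f$ is a cycle, and group them by length. Keep the groups whose
size equals the number of vertices of their cycle, and whose cycle has a light
side. There are $O(m)$ of these, and each is expanded in $O(m)$ time.
\end{proof}

Given a threshold and initial sets $A(x)$, \emph{pruning} is the exhaustive use of
the following rule from \cite{ST94}: if a hole $Q$ of an edge $xx'$ is disjoint
from $A(x)$, delete $Q$ from $A(x')$. The result is the largest escape contained in
the initial sets. With counters, pruning takes $\tO(m^2)$ time.

\subsection{Algorithm for Theorem~\ref{theo-3}}

\begin{lemma}\label{lem-seeds}
In $\tO(m^2)$ time we can determine which light isometric disks are carvable.
\end{lemma}
\begin{proof}
First consider one such disk $D$ with $\omega(D)\le K$. Prune in $H_D$ at threshold
$K$, starting with $A(x)$ equal to $\infty$ together with the faces of $D$ not
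incident to $x$. The face $\infty$ is never deleted, so rules for holes containing
it can be ignored. We claim that $D$ is carvable if and only if the resulting
escape does not visit $D$.

If $D$ is carvable, it is a side of a full bond carving of $H_D$ of width at most
$K$. No singleton in $D$ is visited, so $D$ is not visited, by
Lemma~\ref{lem-catch}. If $D$ is not carvable, then $H_D$ has a $K$-tangle over the
singletons, all of which are short. Its true holes lie in the initial sets, so they
survive. For $x\in V(\partial D)$ we have $h(x)\subseteq D$, so $D$ is visited.

To treat all disks, take the inclusion forest of the light isometric disks of order
at most $K$. Divide it into paths by joining each disk to its largest child. Each
face lies in the top disk of $O(\log m)$ paths. It therefore suffices to handle a
path $D_1\subset\dots\subset D_r$ in time $\tO(|E(H_{D_r})|^2)$.

Distances in $H_{D_i}$ agree with those in $H$. So an edge that is noisy for $e$ in
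$H_{D_i}$ is noisy for $e$ in $H_{D_j}$ for all $j>i$. A hole of $e$ in $H_{D_i}$
that avoids $\infty$ is thus a union of holes in $H_{D_j}$, and its pruning rule is
a consequence of theirs. For fixed $e$, these holes over all $i$ form a laminar
family. We compute its forest by union-find, going from $i=r$ down to $1$.

Use these forests as gates, as in Lemma~\ref{lem-prop}, with one input for each
pair of a vertex $x$ and a face of $D_r$ not incident to $x$. At stage $i$, switch
on the rules for the holes that first appear in $H_{D_i}$, and continue the
propagation. After this stage, the sets $A(x)\cap D_i$ for $x\in V(D_i)$ are those
given by pruning in $H_{D_i}$. Each gate is processed a constant number of times
over all stages, which gives the time bound.
\end{proof}

Let $\PP$ consist of the maximal sets among the singletons and the carvable light
isometric disks. By Lemma~\ref{lem-iso}, it is a partition of $F$ into carvable
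light disks. Let $t^*$ be the least width of a carving over $\PP$. A full carving
is a carving over $\PP$, so $t^*\le K$.

\begin{lemma}\label{lem-normal}
There is a bond carving over $\PP$ of width $t^*$ in which each part is tight in
the member of $\PP$ containing it.
\end{lemma}
\begin{proof}
Among the carvings over $\PP$ of width $t^*$, minimize the sum of the orders of the
parts. Subject to this, maximize the number of parts. Let $X\subseteq P\in\PP$ be a
part, and let $W$ have least order subject to $X\subseteq W\subseteq P$. For each
side $Y$ disjoint from $X$, we have $\omega(W\setminus Y)\ge\omega(W)$. So
$\omega(Y\setminus W)\le\omega(Y)$ by (\ref{eq-pos}). We may therefore replace $X$
by $W$, remove $W$ from the other parts and discard empty parts, without increasing
any order. By minimality $\omega(X)=\omega(W)$, so $X$ is tight in $P$.

The set $\ov X$ is connected. Otherwise it has a component inside $P$, as $\ov P$
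is connected, and adding this component to $X$ lowers the order. The set $X$ is
also connected. Otherwise we could divide it into its components, which increases
the number of parts but neither the sum nor the width. So all parts are disks, and
Lemma~\ref{lem-st}(b) applies.
\end{proof}

Fix this carving, and let $Z,\ov Z$ be its sides of order $t^*$. Its parts are
carvable by Lemma~\ref{lem-tight}(a). Hence \emph{$Z$ and $\ov Z$ are carvable
disks}. We can find them without knowing the carving.

\begin{lemma}\label{lem-findZ}
The pair $\{Z,\ov Z\}$ can be found in $\tO(m^2)$ time.
\end{lemma}
\begin{proof}
For a threshold $t$, define the initial set $A(x)$ by removing from $F$
\begin{itemize}
\item[(i)] each face incident to $x$ that has order at most $t$; and
\item[(ii)] each side of a cycle $C_f$ that is contained in a member of $\PP$,
where $f$ ranges over the noisy edges outside the shortest path tree rooted at $x$.
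\end{itemize}
This takes one traversal of $T^*$ for each $x$. We claim that pruning empties all
sets if and only if $t\ge t^*$.

If $t<t^*$, there is a $t$-tangle over $\PP$. All the removed sets are small sides
of short closed walks through $x$. So the true holes avoid them and survive.

Let $t\ge t^*$. By Lemma~\ref{lem-catch}, it suffices to show that each part $X$ of
our carving is removed from $A(x)$ for each $x\in V(\partial X)$. Let
$X\subseteq P\in\PP$. If $P$ is a singleton, (i) applies. Otherwise $P$ is
isometric, so shortest paths between vertices of $\partial X$ stay in $H_P$. They
even stay in $H_X$. If not, one of them contains a shortcut of $\ov X$ lying in
$H_P$. One of the two resulting disks contains $\ov P$, and its complement
contradicts the tightness of $X$ in $P$.

So for each non-tree edge $f$ of $\partial X$, the cycle $C_f$ lies in $H_X$ and
has a side contained in $X$. The edge $f$ is noisy for $x$, so (ii) removes this
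side. These cycles sum to $\partial X$ modulo two, so their sides cover $X$. The
claim is proved.

The outcome of the test changes only when $t$ passes the order of a face or one of
the $O(m^2)$ values $\ell_p(f)$. So $t^*$ is one of these values, and binary search
finds it. We then know a closed walk of length $t^*$ that uses no edge more than
four times. By the perturbation, this walk is $\partial Z$.
\end{proof}

Starting with $Z$ and $\ov Z$, divide disks by Lemma~\ref{lem-tight}(b) until all
are solid. Call the final disks \emph{cells}. Each disk that occurs is tight in $Z$
or in $\ov Z$, and is therefore carvable. The cut $\partial Z$ may be unbalanced,
but the next lemma shows that the division into cells is balanced.

\begin{lemma}\label{lem-balance}
Every cell has at most $2m/3$ faces.
\end{lemma}
\begin{proof}
Suppose that a cell $X$ has more, say $X\subseteq Z$. Then $Z$ is not a part of our
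bond carving, so it is the disjoint union of two disks of smaller order. Their
common boundary is a shortcut of $Z$. So $Z$ was divided, say into
$Z_1\supseteq X$ and $Z_2$. Each of $X,Z_1,Z_2$ has order less than $t^*$.

By Lemma~\ref{lem-dual}, there is a tangle over $\PP$ whose short sets are those of
order less than $t^*$. Every side of the carving that is properly contained in $Z$
or in $\ov Z$ is short. By (\ref{eq-two}) and induction from the parts, it is
small. Hence every short subset of $\ov Z$ is small, because $\ov Z$ is a part or a
union of two small sets. Moreover, $X\cap Y$ is short for every side
$Y\subseteq Z$, by Lemma~\ref{lem-tight}(a) and $\omega(X)<t^*$. The same induction
shows that $X$ is small. Likewise $Z_1$ and $Z_2$ are small.

The set $\ov X$ is light. It is also carvable, since the divisions we made extend
to a full carving of width at most $K$ that has $X$ as a side. If $\ov X$ were
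solid, it would be isometric. It would then lie in a member of $\PP$ and be small,
which is impossible. So a shortcut divides $\ov X$ into two disks of order less
than $\omega(X)$. One of them is big. Its complement $W$ is small, contains $X$,
and satisfies $\omega(W)<\omega(X)$.

Let $Y$ be $Z_1$ or $Z$. As $X$ is tight in $Y$, we have
$\omega(W\cap Y)\ge\omega(X)>\omega(W)$. So (\ref{eq-sub}) gives
$\omega(W\cup Y)<\omega(Y)\le t^*$. By (\ref{eq-two}), $W\cup Z_1$ is small, and
then so is $W\cup Z=(W\cup Z_1)\cup Z_2$. But the complement of $W\cup Z$ is a
short subset of $\ov Z$, and is small as well. This is a contradiction.
\end{proof}

\noindent{\bf Procedure} Carve$(H)$\\
{\bf Input:} An instance $H$ with $m$ faces.\\
{\bf Output:} A full bond carving of $H$ of width at most $2k$.
\begin{enumerate}
\item If $m\le6$, find the carving by exhaustive search and return it.
\item Perturb the lengths, and compute $\PP$ by Lemmas~\ref{lem-iso}
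and~\ref{lem-seeds}.
\item Find $Z$ by Lemma~\ref{lem-findZ}. Divide $Z$ and $\ov Z$ into cells, and
record the divisions as a bond carving whose parts are the cells.
\item For each cell $X$ with $|X|\ge2$, call Carve$(H_X)$ with the unperturbed
lengths. Attach the result at the leaf $X$, by merging the links at the leaves $X$
and $\infty$ into one link. Return the tree.
\end{enumerate}

It remains to bound the cost of the recursion and of the arithmetic.

\medskip
\noindent{\bf Theorem~\ref{theo-3}.} {\it Given a planar graph $G$ with $n$
vertices and $k=\bw(G)$, one can construct a branch-decomposition of $G$ of width
$k$ in $\tO(n^2)$ expected time.}
\medskip

\begin{proof}
Apply Carve to the radial graph. Cells are carvable, so each $H_X$ is an instance.
All sides created are disks of order at most $K$. By Lemma~\ref{lem-st}(a), the
output is a branch-decomposition of width $k$.

To divide $Z$ in Step 3, first compute all shortest paths of $H_Z$. By uniqueness,
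a shortest path of $H_Z$ between two vertices of a current disk $Y$ stays in $H_Y$.
So we look for two vertices of $\partial Y$ whose shortest path starts with an edge
outside $\partial Y$, and follow this path until it returns to $\partial Y$. If
there is no such pair, $Y$ is solid. The cycle $\partial Y$ has at most $2k$
vertices, so each of the $O(m)$ disks costs $O(k^2+m)$ time. We treat $\ov Z$ in
the same way. One call thus takes $\tO(m^2+mk^2)$ time, apart from recursion.

By Lemma~\ref{lem-balance}, the recursion has depth $O(\log n)$. There are at least
two cells, and $H_X$ has $|X|+1$ faces. So the sum of $m-2$ over the instances at
one depth never increases, and these instances have $O(n)$ faces in total. Since
$k^2=O(n)$, the total time is $\tO(n^2)$.

Finally we implement the comparisons. Each perturbed length that we compare is a
sum of $O(1)$ lengths of edges, faces and shortest paths, in which each edge occurs
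at most four times. We compare the integer parts first, and then the vectors of
edge multiplicities lexicographically. Store the vector of each path or face in a
persistent balanced binary tree over the edges, so that extending a path by an edge
takes $O(\log n)$ time. Choose a prime $q$ of size $n^{O(1)}$ and an independent
random residue modulo $q$ for each edge. At each tree node, store the sum of the
residues in its range, with multiplicities. These fingerprints are additive, so one
descent finds the first coordinate at which two sums differ.

Each test of equality errs with probability at most $1/q$. The error-free execution
does not depend on the residues and makes $\tO(n^2)$ tests. So for a large enough
$q$, the execution is error-free with probability at least $1/2$. We abort it if it
fails or exceeds the time bound. We check in $O(n^2)$ time that the output is a
full bond carving of width at most $2k$, and restart if it is not. The expected
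number of runs is at most two.
\end{proof}

\section{Concluding remarks}\label{sec-rem}

Every cut produced by Carve is a cycle of the radial graph. For a biconnected plane
graph, the output is therefore an optimal sphere-cut decomposition, which is the
form needed by the dynamic programming algorithms of \cite{DPBF10}. Randomness is
used only to compare perturbed lengths.

We do not obtain a subquadratic construction. The perturbation of
Section~\ref{sec-con} destroys the bound of Lemma~\ref{lem-count}, which relies on
unit lengths, so the two algorithms do not combine directly. It is open whether an
optimal decomposition can be built in $\tO(nk)$ time. It is also open whether the
branchwidth of a planar graph can be computed in $\tO(n)$ time for all $k$.

\end{document}
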